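\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sw}{\mathrm{Sw}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\begin{document}

\title[Wild vanishing cycles and twisted de Rham lattices]{Wild vanishing cycles of hypersurface singularities and twisted de Rham lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in k[[x_1,\ldots,x_n]]$ have finite Milnor number, $k$ an algebraically closed field of characteristic $p>0$, and let $F$ be a lift of $f$ to the Witt vectors. We show that the number $b(f)$ of vanishing cycles of $f$ is the limit of $1/N$ times the length of
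$\Omega^n/\big(\langle p,F^{p-1}\rangle^N\Omega^n+(d+dF\wedge)\Omega^{n-1}\big)$.
The elementary divisors of these modules give all ramification breaks of the vanishing cycles, and one explicit $N$ decides whether $f$ has wild vanishing cycles. There is no restriction on $n$ or $p$, and no resolution of singularities is used. As an application we prove the sharp bound $\tau(f)\leq\frac{p}{p-1}\,b(f)$ for the Tjurina number. For plane curves it reads $\tau\leq\frac p{p-1}(2\delta-r+1)$.
\end{abstract}
\maketitle

\section{\bf Introduction}
Fix an algebraically closed field $k$ of characteristic $p>0$ and write $x=(x_1,\ldots,x_n)$. For $f\in k[[x]]$ with $f(0)=0$ let $J(f)$ be the ideal of its partial derivatives. The {\em Milnor number} and the {\em Tjurina number} are
$$\mu(f)=\dim k[[x]]/J(f),\qquad \tau(f)=\dim k[[x]]/\langle f,J(f)\rangle.$$
Unless stated otherwise we assume $0<\mu=\mu(f)<\infty$.

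Such an $f$ is right equivalent to a polynomial \cite{BGM12}. The $\ell$-adic vanishing cycles of this polynomial at the origin lie in degree $n-1$ and form a representation $\Phi(f)$ of the inertia group of $k((t))$. By Artin approximation it does not depend on the polynomial. Let $\Phi(f)=\bigoplus_{\sigma\geq0}\Phi_\sigma$ be its decomposition by {\em breaks} (upper numbering), and put
$$b(f)=\dim\Phi(f),\qquad \Sw(f)=\sum_\sigma\sigma\dim\Phi_\sigma .$$
These are the numbers of {\em ordinary} and of {\em wild} vanishing cycles. Deligne \cite{Del73} proved that
\begin{equation}\label{eq:deligne}
\mu(f)=b(f)+\Sw(f).
\end{equation}
So commutative algebra gives the sum of the two numbers, but does not separate them. For $n=2$ they are separated by the formula $b(f)=2\delta(f)-r(f)+1$, with $\delta$ the delta invariant and $r$ the number of branches (\cite{Del73}, \cite{MW01}).

Nguyen \cite{Ng14} raised the problem of characterizing the plane curve singularities with $\Sw(f)=0$, and showed that this vanishing holds when $p$ exceeds the kappa invariant. Further criteria for plane curves, in terms of semigroups and Newton trees, are given in \cite{GP16}, \cite{HRS15} and \cite{AC24}. For degenerations of proper curves there is T.~Saito's criterion \cite{Sai87}. In higher dimension the conductor formula of Kato and Saito \cite{KS04} requires a model with normal crossings, which is not known to exist in general.

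In this paper we solve the problem in every dimension, starting from the equation alone. Let $W$ be the ring of Witt vectors of $k$ and let $F\in W[[x]]$ be any lift of $f$ with $F(0)=0$. The twisted de Rham cohomology
$$H=\Omega^n/(d+dF\wedge)\Omega^{n-1}$$
of $W[[x]]$ is a free $W$-module of rank $\mu$. Let $H_N\subset H$ be the image of $\langle p,F^{p-1}\rangle^N\Omega^n$. Our main result (Theorem \ref{thm:main}) states that
$$b(f)=\lim_{N\to\infty}\frac{\length H/H_N}{N},\qquad
\Sw(f)=\lim_{N\to\infty}\frac{\length H_N/p^NH}{N}.$$
More precisely, each break $\sigma$ accounts for $(1+\sigma)\dim\Phi_\sigma$ cyclic summands of $H/H_N$, each of length $N/(1+\sigma)+o(N)$. We do not make this error term explicit, but for the vanishing of $\Sw(f)$ we obtain a finite test (Theorem \ref{thm:test}):
$$\Sw(f)=0\iff H_N\subset p^{N-7\mu^2}H\quad\text{for }N=30\mu^4 .$$

We then apply the method to the Tjurina number. Over $\mathbb C$ it is at most the number of vanishing cycles, and this fails in characteristic $p$. We prove in Theorem \ref{thm:tau} that the correct inequality is
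$$\tau(f)\leq\frac{p}{p-1}\,b(f).$$
Equality holds for $x^p+x^{p+1}$ and for the plane curve $x^p+y^{p+1}=0$. We also show that $f^m\in J(f)$ forces all breaks to be at most $\frac{pm}{p-1}-1$, which is again sharp (Corollary \ref{cor:breaks}).

The proofs use Dwork's cohomology in the form of Adolphson and Sperber \cite{AS00}, Laumon's stationary phase \cite{Lau87} and the theory of $p$-adic differential equations \cite{Ked10}. That wild ramification is reflected in $p$-adic radii of convergence {\em near the boundary} of a disc is well known; see \cite{CM00}, \cite{Ked06}, and \cite{AM15} for a $p$-adic stationary phase formula. Our point is that the radii of Dwork's module obey their boundary law far away from the boundary, up to a circle on which the module has a local and integral description. On that circle they can be read off from the lattices $H_N$.

Section \ref{sec2} introduces these lattices and relates them to a differential equation. Its radii are computed in Section \ref{sec3}. The main theorems and their applications are in Section \ref{sec4}.

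\section{\bf Twisted de Rham lattices}\label{sec2}
In this section we define the invariants $e_i(N)$, and show in Proposition \ref{pro:sol} that they measure the growth of the solutions of a linear differential equation. We normalize $v(p)=1$ and $|p|=1/p$. For a ring $A$ of series in $x$, $\Omega^i_A$ is the free $A$-module on the $i$-fold wedge products of the $dx_j$, and $\Omega^i=\Omega^i_{W[[x]]}$. The differential $d$ acts on $x$ only, and $d_P=d+dP\wedge$.

\begin{definition}\label{def:H}{\rm
Let $F\in W[[x]]$ lift $f$, with $F(0)=0$, and let $I=\langle p,F^{p-1}\rangle$. The {\em twisted de Rham lattice} of $f$ is $H=\Omega^n/d_F\Omega^{n-1}$, and $H_N$ is the image of $I^N\Omega^n$ in $H$. As $H\cong W^\mu$ (Lemma \ref{lm:free}) and $p^NH\subset H_N$, we can write
$$H/H_N\cong\bigoplus_{i=1}^\mu W/p^{e_i(N)},\qquad 0\leq e_1(N)\leq\cdots\leq e_\mu(N)\leq N.$$
}\end{definition}

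\begin{remark}\label{rm:inv}{\rm
(a) The $e_i(N)$ do not depend on $F$. Another lift is $F+pG$ with $G(0)=0$. It defines the same ideal $I$, and multiplication by the unit $\exp(pG)\in W[[x]]$ carries $d_{F+pG}$ to $d_F$. The $e_i(N)$ are also invariant under right equivalence, because coordinate changes lift to $W$.

(b) Let $F=x^m$ with $n=1$ and $p\nmid m$. In $H$ one has
$$F^jx^{i-1}dx=(-1)^j\,\tfrac im\left(\tfrac im+1\right)\cdots\left(\tfrac im+j-1\right)x^{i-1}dx\qquad(0<i<m).$$
The coefficient is divisible by $j!$, so $F^{p-1}$ behaves asymptotically like a multiple of $p$. We will see that this behaviour characterizes $\Sw(f)=0$.
}\end{remark}

Let $O=W\langle\lambda^{\pm1}\rangle$ be the $p$-adic completion of $W[\lambda^{\pm1}]$, let $\bar O=O/p$, and put
$$Q=k[[x_1^p,\ldots,x_n^p]]/\langle f_{x_1}^p,\ldots,f_{x_n}^p\rangle.$$
The $p$-th power map is a semilinear isomorphism from $k[[x]]/J(f)$ onto $Q$. The reduction modulo $p$ in the next lemma is of a known type; compare \cite{OV07} and \cite[\S9]{PS26}.

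\begin{lemma}\label{lm:free}
Let $P\in O[[x]]$ satisfy $dP\equiv\lambda\,df$ modulo $p$. The complex $(\Omega^\bullet_{O[[x]]},d_P)$ has cohomology only in degree $n$, where it is a free $O$-module $\cH$ of rank $\mu$. Moreover $\cH/p\cH$ is free of rank one over $\bar O\otimes_kQ$. The same holds with $W$ and $1$ in place of $O$ and $\lambda$.
\end{lemma}
\begin{proof}
Modulo $p$ we have the Koszul complex of the commuting operators $\nabla_i=\partial_{x_i}+\lambda f_{x_i}$ on $\bar O[[x]]$. It consists of finite free modules over $\bar O[[x_1^p,\ldots,x_n^p]]$. Jacobson's formula gives
$$\nabla_i^p=\lambda^pf_{x_i}^p+\lambda\,\partial_{x_i}^pf=\lambda^pf_{x_i}^p.$$
So the cohomology is killed by the ideal $\mathfrak a$ generated by the regular sequence $f_{x_1}^p,\ldots,f_{x_n}^p$. By the acyclicity lemma it vanishes in degrees less than $n$.

In degree $n$ it equals the top de Rham cohomology of $\bar O[[x]]/\mathfrak a\bar O[[x]]$, on which the connection has zero $p$-curvature. By Cartier descent \cite[Thm.~5.1]{Kat70}, this module is the Frobenius pull-back of its module $E$ of horizontal sections, with the canonical connection. Its top cohomology is thus $E\cdot(x_1\cdots x_n)^{p-1}dx$. By faithful flatness $E$ is invertible over $\bar O\otimes Q$. It is free, since the reduced quotient $\bar O$ of this ring is principal. The terms of the original complex are $p$-torsion free and $p$-adically complete, so the assertions over $O$ follow.
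\end{proof}

Call $h\in k[x]$ a {\em Deligne polynomial} if its degree $D$ is prime to $p$ and its leading form defines a smooth hypersurface in $\mathbb P^{n-1}$. The partials of the leading form are then a regular sequence.

\begin{lemma}\label{lm:model}
There is a Deligne polynomial $h$ with $h(0)=0$, whose zero set is smooth outside the origin, such that $f$ is right equivalent to $h$ if $p$ is odd, and to $h+h^2$ if $p=2$.
\end{lemma}
\begin{proof}
Put $g=f$ for $p$ odd and $g=f+f^2+f^4+\cdots$ for $p=2$; in the second case $f=g+g^2$ and $dg=df$. The series $g$ is right $m$-determined for some $m$ \cite{BGM12}. Choose $D\geq m+2$ prime to $p$, and add to the $m$-jet of $g$ a general combination of the monomials of degrees $m+1,\ldots,D$. These monomials span the $1$-jets at every point other than the origin. Being singular at such a point therefore imposes $n+1$ conditions, and a general $h$ has the required properties.
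\end{proof}

From now on we assume that $f=h$, resp.\ $f=h+h^2$. Then $df=dh$ and $\langle f\rangle=\langle h\rangle$ in $k[[x]]$. The breaks of $f$ and $h$ agree, because the two functions differ by an automorphism of $k[[t]]$. Write $h=\sum c_ax^a$ and $\tilde h=\sum[c_a]x^a$, with Teichm\"uller coefficients. We have $I=\langle p,\tilde h^{p-1}\rangle$.

We next choose a convenient lift, using Dwork's splitting function (see \cite[\S2]{AS00}). Let $\gamma$ be a zero of $\sum_{i\geq0}t^{p^i}/p^i$ with $v(\gamma)=1/(p-1)$, and let $K=W[1/p](\gamma)$. The Newton polygon shows that $\gamma^{p-1}\in\mathbb Q_p$. Hence the numbers
$$\beta_j=\gamma^{-p^j}\sum_{i\leq j}\gamma^{p^i}/p^i=-\gamma^{-p^j}\sum_{i>j}\gamma^{p^i}/p^i$$
lie in $\mathbb Q_p$, with $\beta_0=1$ and $v(\beta_j)=p^j-j-1\geq0$. Put
\begin{equation}\label{eq:P}
P(\lambda,x)=\sum_a\sum_{j\geq0}\beta_j\,(\lambda[c_a]x^a)^{p^j}.
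\end{equation}
Modulo $p$ this is $\lambda h$ for $p$ odd and $\lambda h+\lambda^2h^2$ for $p=2$. In both cases $dP\equiv\lambda\,df$ and $\partial_\lambda P\equiv h$, and $F=P(1,x)$ lifts $f$.

The module $\cH$ of Lemma \ref{lm:free} satisfies $\cH/(\lambda-1)\cH=H$. It carries the connection $\nabla=\partial_\lambda+\partial_\lambda P$, and
\begin{equation}\label{eq:pcurv}
\nabla^p\text{ acts on }\cH/p\cH\cong\bar O\otimes Q\text{ as multiplication by }h^p.
\end{equation}
Choose forms $\omega_1,\ldots,\omega_\mu$ giving a basis of $\cH$, and define a matrix $\cA$ over $O$ by $\nabla\omega_i=\sum_j\cA_{ij}\omega_j$. Put $z=\lambda-1$, so that $O\subset W[[z]]$. The dual connection on $\cH^\vee$ is $\partial=d/dz-\cA$. For $\phi\in\mathrm{Hom}_W(H,K)$ let $u_\phi\in K[[z]]^\mu$ be the solution of $\partial u=0$ with $u(0)=(\phi(\omega_i))_i$, and put
$$|\phi|_N=\sup_{H_N}|\phi|.$$
For a vector or matrix $u$ of power series, $\|u\|_j$ denotes the largest absolute value of a coefficient of $z^0,\ldots,z^j$.

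\begin{proposition}\label{pro:sol}
For all $\phi$ and all $N\geq1$ one has
$$p^{-1}\|u_\phi\|_{(p-1)N}\leq p^N|\phi|_N\leq p^2N\,\|u_\phi\|_{(p-1)N}.$$
\end{proposition}
\begin{proof}
Let $m_i=\sup|\phi(\tilde h^i\Omega^n)|$. This sequence is non-increasing, and
\begin{equation}\label{eq:mi}
p^N|\phi|_N=\max_{i\leq N}p^im_{(p-1)i}.
\end{equation}
{\bf Step 1:} We claim that $\|u_\phi\|_j=\max_{i\leq j}m_i/|i!|$.

Put $\Delta=P(1+z,x)-P(1,x)$. For $\omega\in\Omega^n[[z]]$ define $\tilde u(\omega)=\phi(e^\Delta\omega)\in K[[z]]$, applying $\phi$ to each coefficient. The map $\tilde u$ is $W[[z]]$-linear, kills $d_P\Omega^{n-1}[[z]]$, and satisfies $\tilde u(\nabla\omega)=\tilde u(\omega)'$. Hence $u_\phi=(\tilde u(\omega_i))_i$. By $z$-adic completeness the $\omega_i$ generate $\Omega^n[[z]]$ over $W[[z]]$ modulo the image of $d_P$. Thus $\|u_\phi\|_j=\sup_\omega\|\tilde u(\omega)\|_j$.

Modulo $pzW[[x,z]]$ the series $\Delta$ equals $z\tilde h$ for $p$ odd and $z\tilde h+z^2\tilde h^2$ for $p=2$. So $e^\Delta$ is a unit of $W[[x,z]]$ times $\epsilon(z\tilde h)$, where $\epsilon(w)=\exp(w)$, resp.\ $\exp(w+w^2)$. The unit does not affect the supremum. The $i$-th coefficient of $\epsilon$ has absolute value $1/|i!|$; for $p=2$ this holds because $\sum_l\binom i{2l}(2l)!/l!$ is odd. The claim follows.

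\noindent{\bf Step 2:} For $j\geq1$ one has $\frac j{p-1}-\log_pj-1\leq v(j!)\leq\frac j{p-1}$. If $j\leq(p-1)N$ and $i=\lfloor j/(p-1)\rfloor$, then $m_j/|j!|\leq p^{i+1}m_{(p-1)i}$. If $j=(p-1)i$ with $i\leq N$, then $p^im_j\leq p^2N\,m_j/|j!|$. Now compare Step 1 with \eqref{eq:mi}.
\end{proof}

\section{\bf Radii of convergence and breaks}\label{sec3}
The aim of this section is Theorem \ref{thm:radii}, which expresses the radii of convergence of $\cH$ through the breaks of $\Phi(f)$.

For a coordinate $t$, let $K_\rho$ be the completion of $K(t)$ for the Gauss norm $|\cdot|_\rho$. The (intrinsic) {\em radius} of an irreducible differential module $(V,\nabla)$ over $K_\rho$ is $|\gamma|/(\rho|\nabla|_{\rm sp})\in(0,1]$, where $|\nabla|_{\rm sp}$ is the spectral norm. The {\em radii} of an arbitrary module are those of its Jordan--H\"older factors, each repeated according to its rank. For a module on an annulus or a disc we speak of its radii {\em at $|t|=\rho$}.

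\begin{remark}\label{rm:facts}{\rm
We use the following facts from \cite{Ked10}.

(a) (Chapters 6 and 9, Thm.~10.6.2.) If $G_j$ is the matrix of $\nabla^j$, the smallest radius is
$$|\gamma|/(\rho|\nabla|_{\rm sp})=\min\{1,\ \rho^{-1}\liminf|G_j/j!|_\rho^{-1/j}\}.$$
The radii are unchanged by duality, by extension of $K$, and by pull-back along $t\mapsto t^m$ with $p\nmid m$. Tensoring with a rank one module of radius $R'$ turns a radius $R\neq R'$ into $\min\{R,R'\}$. Every module over $K_\rho$ is a direct sum of submodules each having all its radii equal.

(b) (\S\S10.3--10.6.) If all radii $R$ exceed $|\gamma|^p$, pull-back along $t\mapsto t^p$ replaces them by the $R^{1/p}$. Push-forward replaces a radius $R>|\gamma|$ by $R^p$ and $p-1$ copies of $|\gamma|^p$, and a radius $R\leq|\gamma|$ by $p$ copies of $|p|R$. In particular the radii of the push-forward determine the original ones.

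(c) (\S6.5.) The radii smaller than $|\gamma|$ are determined by the norms of the coefficients of the monic equation satisfied by a cyclic vector.

(d) (Thm.~11.3.2.) On an annulus or a disc, the sum of the $i$ largest among the numbers $-\log(\rho R)$, for $R$ a radius at $|t|=\rho$, is a continuous, convex, piecewise affine function of $\log\rho$. Suppose that the circle $|t|=1$ lies inside the annulus. The sum over all radii is then subharmonic there: its outgoing slopes towards $0$, towards $\infty$ and into the discs $|t-c|<1$, $|c|=1$, have non-negative sum.

(e) (Thm.~12.4.2.) Suppose that on an open annulus the radii are $\rho^{-s_1},\ldots,\rho^{-s_\nu}$ with constant $s_i$, for $\rho$ in an interval not containing $1$. Then the module is a direct sum of submodules on each of which the $s_i$ are all equal.

(f) (Dwork--Robba, \S18.2.) If a module of rank $\mu$ over $K_1$ has all radii equal to $1$, then $|G_j/j!|_1\leq j^{\mu-1}\max_{0\leq i<\mu}|G_i/i!|_1$ for $j\geq1$.
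}\end{remark}

\begin{lemma}\label{lm:growth}
Let $(V,\partial)$ be a differential module on an open annulus containing the circle $|\lambda|=1$. Assume that all its radii at $|\lambda|=\rho$ equal $R\rho^{-s}$, with $R$ and $s$ constant. Fix a basis of $V$ over $K\langle\lambda^{\pm1}\rangle$.
\begin{itemize}
\item[(i)] If $R<\rho<1$, all radii of $V$ at $|z|=\rho$ equal $R/\rho$.
\item[(ii)] One has $\|u\|_j=e^{o(j)}R^{-j}|u(0)|$, uniformly for all horizontal sections $u$ over $K[[z]]$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For $|c|=1$ let $T_c(\rho)$ be the sum of the numbers $-\log(\rho R')$ over the radii $R'$ at $|\lambda-c|=\rho$. The norm of $G_j$ at this point is at most its norm at $|\lambda|=1$. So for $R<\rho\leq1$ we have $\rho R'\geq R$ by Remark \ref{rm:facts}(a), and $T_c(\rho)\leq T_c(1)$. The outgoing slopes into the discs $|\lambda-c|<1$ are therefore non-positive. Those towards $0$ and $\infty$ cancel by hypothesis. By subharmonicity the former all vanish, and convexity gives $T_1(\rho)\geq T_1(1)$. Hence $\rho R'=R$ for every $R'$.

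(ii) The upper bound follows from Taylor's formula and Remark \ref{rm:facts}(a). The lower bound is trivial for $R=1$, so let $R<\rho<1$. By (i), all radii of $V_\rho=V\otimes K_\rho$ (in the coordinate $z$) are less than $1$. The trivial module has radius $1$. So $V_\rho$ has no non-zero horizontal vector, and by Remark \ref{rm:facts}(a) every extension of the trivial module by $V_\rho$ splits. This means that $\partial$ is bijective on the $K$-Banach space $V_\rho$. By the open mapping theorem, $|w|_\rho\leq C_\rho|\partial w|_\rho$ for all $w\in V_\rho$.

Let $w$ be the truncation of $u$ in degrees $\leq j$. Then $\partial w$ is divisible by $z^j$. Its coefficients are at most $C\|u\|_j$, since the connection matrix has bounded coefficients. Thus
$$|u(0)|\leq|w|_\rho\leq CC_\rho\,\rho^j\|u\|_j .$$
As $\rho$ can be arbitrarily close to $R$, this proves (ii).
\end{proof}

For the next proposition $h$ is an arbitrary Deligne polynomial, $P$ is given by \eqref{eq:P}, and $\nu=(D-1)^n$. Let $\cM$ be the $n$-th cohomology of $d_P$ over $W\langle\lambda^{\pm1},x\rangle$, with the connection $\nabla$. Let $\psi$ be a non-trivial character of $\mathbb F_p$ and
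$$\cF=R^n\mathrm{pr}_!\,\mathcal L_\psi(y\,h(x)),\qquad \mathrm{pr}:\mathbb G_m\times\mathbb A^n\to\mathbb G_m .$$
By \cite[3.7.3]{Del80}, $\cF$ is lisse of rank $\nu$ and the other direct images vanish. We put $\lambda=\gamma y$, so the circle $|\lambda|=1$ is $|y|=|\gamma|^{-1}$.

\begin{proposition}\label{pro:dwork}
The module $\cM$ is free of rank $\nu$, and $\cM\otimes_WK$ extends to a differential module $M$ on $0<|y|<|\gamma|^{-p}$. For $1\leq\rho<|\gamma|^{-p}$ its radii at $|y|=\rho$ are $\rho^{-s_1},\ldots,\rho^{-s_\nu}$, where $s_1,\ldots,s_\nu\in[0,1]$ are the breaks of $\cF$ at $\infty$.
\end{proposition}
\begin{proof}
There are five steps. The first two are Dwork's construction with a parameter; we give them because the exact range of $y$ matters.

\noindent{\bf Step 1:} {\it The module $M$.} Give $x^adx_J$ the degree $|a|+|J|$, and let $\tilde h_D$ be the leading form of $\tilde h$. The Koszul complex $(\Omega^\bullet_{W[x]},d\tilde h_D\wedge)$ has cohomology only in degree $n$, free on a set $\mathcal B$ of $\nu$ monomial forms. Choose a $W$-linear homotopy $\eta$, homogeneous of degree $-D$, which retracts the complex onto the span of $\mathcal B$. Write
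$$\lambda^{-1}d_P=d\tilde h_D\wedge{}+E.$$
Whenever the geometric series in $\eta E$ converges, the homological perturbation lemma shows that the cohomology of $d_P$ is again free on $\mathcal B$ and concentrated in degree $n$. Modulo $p$ the operator $\eta E$ lowers degrees. Hence $\cM/p\cM$, and so also $\cM$, is free on $\mathcal B$.

Now let $y$ range over a thin closed annulus, or be a point of it (possibly a Gauss point). Call $\xi>1$ {\em admissible} if, throughout,
$$|\gamma|^{-1}<|y|\xi^D<|\gamma|^{-p},\qquad\text{that is,}\qquad 1<|\lambda|\xi^D<p .$$
Admissible $\xi$ exist near every $y$ with $0<|y|<|\gamma|^{-p}$. Consider forms converging on $|x_i|\leq\xi$, with $\|x^adx_J\|=\xi^{|a|+|J|}$. Then $\|\eta\|\leq\xi^{-D}$. Since $v(p^j\beta_j)=p^j-1$, we also have
$$\|E\|\leq\sup_y\,\max\Big\{|\lambda|^{-1},\ \xi^{D-1},\ \xi^D\sup_{j\geq1}\big(|p\lambda|\xi^D\big)^{p^j-1}\Big\}<\xi^D.$$
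So the cohomology is free on $\mathcal B$, with a continuous projection onto it. Restriction to a smaller annulus or polydisc preserves the basis $\mathcal B$. The matrices of $\nabla$ therefore glue to a differential module $M$, which equals $\cM\otimes K$ on $|\lambda|=1$. At a Gauss point the operator $\partial_\lambda+\partial_\lambda P$ has norm at most $\xi^D$. Hence every radius $R$ of $M$ satisfies
\begin{equation}\label{eq:apriori}
R\geq(|y|\xi^D)^{-1}>|\gamma|^p.
\end{equation}

\noindent{\bf Step 2:} {\it Frobenius.} Let $P^{(p)}$ and $M^{(p)}$ be attached to $\sum c_a^px^a$. The module $M^{(p)}$ is the conjugate of $M$ by an isometry of $K$, so it has the same radii. With $\mathrm{AH}(w)\in1+w\mathbb Z_p[[w]]$ the Artin--Hasse exponential, one has
$$G:=\exp\big(P(\gamma y,x)-P^{(p)}(\gamma y^p,x^p)\big)=\prod_a\mathrm{AH}(\gamma y[c_a]x^a).$$
Let $\mathrm{Tr}$ be the trace of $x\mapsto x^p$ on forms. It sends $x^adx_J/x_J$ to $p^{n-|J|}x^{a/p}dx_J/x_J$ if $p$ divides $a$, and to $0$ otherwise.

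Let $0<|y|<|\gamma|^{-1}$, let $\xi$ be admissible for $y$, and choose $\xi_0>1$ with $|\gamma|^{-1/p}<|y|\xi_0^D<|\gamma|^{-1}$. Then $\xi_0<\xi$, the series $G$ is a unit on the polydisc of radius $\xi_0$, and $\xi_0^p$ is admissible for $y^p$. So $\omega\mapsto\mathrm{Tr}(G\omega)$ is a continuous map of complexes, from radius $\xi$ to radius $\xi_0^p$, and it is compatible with the connections. It induces a horizontal map
$$\alpha:M\longrightarrow(y\mapsto y^p)^*M^{(p)}\qquad\text{on }0<|y|<|\gamma|^{-1}.$$
On $n$-forms, $\mathrm{Tr}\circ G$ is surjective from radius $\xi_0$ to radius $\xi_0^p$, and polynomial forms are dense. So on each fibre the image of $\alpha$ is a dense subspace of a finite-dimensional space. Thus $\alpha$ is surjective, and it is an isomorphism because the ranks agree.

\noindent{\bf Step 3:} {\it Linearity.} Let $g_i(t)$ be the sum of the $i$ largest numbers $-\log R$, for $R$ a radius at $|y|=e^t$. Step 2, \eqref{eq:apriori} and Remark \ref{rm:facts}(b) give $g_i(pt)=p\,g_i(t)$ for $0\leq t<-\log|\gamma|$. In particular $g_i(0)=0$. By convexity $g_i(t)/t$ is non-decreasing for $t>0$. It is also invariant under $t\mapsto pt$, so it is constant on $0<t<-p\log|\gamma|$. The radii are therefore $\rho^{-s_i}$ for certain constants $s_i\geq0$. Taking $|y|=|\gamma|^{-1}$ and $\xi\to1$ in \eqref{eq:apriori} gives $s_i\leq1$. It remains to identify the $s_i$.

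\noindent{\bf Step 4:} {\it Suppose that $h$ is defined over a finite field.} Then $M$ descends to a finite extension of $\mathbb Q_p$. The transpose of $\alpha$ makes $M^\vee$ an overconvergent $F$-isocrystal on $\mathbb G_m$, whose differential slopes at $\infty$ are the $s_i$. By Dwork's trace formula (see \cite[\S2]{AS00}), its Frobenius trace at $y\in\mathbb F_q^\times$ is
$$(-1)^n\sum_{x\in\mathbb F_q^n}\psi\big(\mathrm{tr}_{\mathbb F_q/\mathbb F_p}(y\,h(x))\big),$$
for the character with $\psi(1)=\mathrm{AH}(\gamma)$. This is also the trace on $\cF$.

We use the standard twisting argument. For positive integers $a,m$ prime to $p$, pull both objects back along $y\mapsto y^m$, and tensor them with the Artin--Schreier sheaf, resp.\ isocrystal, of $y^a$. The two $L$-functions coincide. By the $\ell$-adic and $p$-adic trace formulas (\cite{ELS93} for the latter), the two Euler characteristics coincide as well. Let $t_i$ be the breaks of $\cF$ at $\infty$, and let $t=a/m$ differ from all $s_i$ and $t_i$. The Grothendieck--Ogg--Shafarevich formula gives for the first Euler characteristic
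\begin{equation}\label{eq:gos}
-m\Big(\Sw_0(\cF)+\sum_i\max\{t_i,t\}\Big).
\end{equation}
Its $p$-adic analogue (\cite{CM00}, \cite[\S4]{Ked06}) gives for the second the same expression, with the $s_i$ in place of the $t_i$ and the irregularity of $M^\vee$ at $0$ in place of $\Sw_0(\cF)$. Such $t$ are dense in $\mathbb R_{>0}$. So $\sum\max\{t_i,t\}-\sum\max\{s_i,t\}$ is constant in $t$, and the two multisets are equal.

\noindent{\bf Step 5:} {\it The general case.} Choose a finitely generated $\mathbb F_p$-algebra $A\subset k$ containing the $c_a$, over which the Koszul complex of the leading form resolves the free module on $\mathcal B$. Each closed point $\mathfrak m$ of $\mathrm{Spec}\,A$ gives a Deligne polynomial $h_{\mathfrak m}$ over a finite field. By Step 4 it suffices to show that both multisets are the same for $h$ and $h_{\mathfrak m}$, for $\mathfrak m$ in a dense open set.

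The breaks of a sheaf of rank $\nu$ have denominators at most $\nu$. Those of the $h_{\mathfrak m}$ are at most $1$. So all the multisets of breaks in question belong to a finite list, whose members are distinguished by finitely many of the Euler characteristics \eqref{eq:gos}. These are constructible functions on $\mathrm{Spec}\,A$, which settles the case of the breaks.

The $s_i$ are determined by the radii $|\gamma|^{s_i}$ at $|\lambda|=1$. Let $A'\subset k$ be the perfect closure of $A$. By Step 1, $\cM$ is defined over $W(A')\langle\lambda^{\pm1}\rangle$, and it specializes to the module of each $h_{\mathfrak m}$. Push it forward along $\lambda\mapsto\lambda^{p^l}$. By Remark \ref{rm:facts}(b) we can choose $l$ so that all radii become either $1$ or less than $|\gamma|$, for $h$ and for all $h_{\mathfrak m}$. Choose a cyclic vector for the push-forward over the fraction field of $W(A')\langle\lambda^{\pm p^l}\rangle$, and clear denominators. The coefficients of its equation are quotients of determinants, which lie in $W(A')\langle\lambda^{\pm p^l}\rangle[1/p]$. A non-zero element of this ring keeps its Gauss norm under specialization at all $\mathfrak m$ in a dense open set. Remark \ref{rm:facts}(c) and (b) now finish the proof.
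\end{proof}

We return to the singularity $f$ and its polynomial $h$.

\begin{definition}\label{def:eps}{\rm
Let $\varepsilon_1\leq\cdots\leq\varepsilon_\mu$ be the sequence in which $1/(1+\sigma)$ occurs $(1+\sigma)\dim\Phi_\sigma$ times, for each break $\sigma$ of $\Phi(f)$.
}\end{definition}
These multiplicities are integers by the Hasse--Arf theorem, and they add up to $\mu$ by \eqref{eq:deligne}. Note that $\sum\varepsilon_i=b(f)$ and $\sum(1-\varepsilon_i)=\Sw(f)$.

\begin{theorem}\label{thm:radii}
On the circle $|\lambda|=1$ one has $\cH\otimes_WK\cong\bigoplus_{s<1}M_s$, where $M_s$ is a differential module on $1<|y|<|\gamma|^{-p}$ with all radii at $|y|=\rho$ equal to $\rho^{-s}$. The rank of $M_s$ is the number of $i$ with $1-\varepsilon_i=s$. In particular the radii of $\cH$ at $|\lambda|=1$ are the numbers $|\gamma|^{1-\varepsilon_i}$.
\end{theorem}
\begin{proof}
Proposition \ref{pro:dwork} and Remark \ref{rm:facts}(e) give $M=\bigoplus_{s\leq1}M_s$ on this annulus. The rank of $M_s$ is the multiplicity of the break $s$ of $\cF$ at $\infty$.

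Up to a shift, $\cF$ is the restriction to $\mathbb G_m$ of the Fourier transform of $Rh_!\overline{\mathbb Q}_\ell$. The closure of the graph of $h$ in $\mathbb P^n\times\mathbb A^1$ is smooth over $\mathbb A^1$ along the hyperplane at infinity, and so is its intersection with this hyperplane. The origin is the only singular point of $h=0$. So the vanishing cycles of $Rh_!\overline{\mathbb Q}_\ell$ at $0$ are $\Phi(h)$, in degree $n-1$. By stationary phase \cite[2.3.3.1, 2.4.3]{Lau87}, the breaks less than $1$ of $\cF$ at $\infty$ are exactly those of the local Fourier transform of $\Phi(h)$. This transform turns $\Phi_\sigma$ into a representation with the single break $\sigma/(1+\sigma)$ and dimension $(1+\sigma)\dim\Phi_\sigma$. The ranks are therefore as stated, and $\bigoplus_{s<1}M_s$ has rank $\mu$.

The natural horizontal map $\cM\to\cH$ is surjective, because $\cH/p\cH$ is generated by polynomial forms. Choose $m$ with $h^m\in J(f)$. By \eqref{eq:pcurv} we have $\nabla^{pm}\cH\subset p\cH$, so
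\begin{equation}\label{eq:nilp}
\text{all radii of $\cH$ at $|\lambda|=1$ are at least }|\gamma|\,p^{1/(pm)}.
\end{equation}
The radii of $M_1$ on this circle equal $|\gamma|$, so $M_1$ maps to zero. Hence $\bigoplus_{s<1}M_s\to\cH\otimes K$ is a surjection of free modules of the same rank.
\end{proof}

\section{\bf Wild vanishing cycles and Tjurina numbers}\label{sec4}
We can now prove the formula for the breaks (Theorem \ref{thm:main}) and the finite criterion (Theorem \ref{thm:test}). The applications to the Tjurina number and to the size of the breaks come after them.

\begin{theorem}\label{thm:main}
Let $f\in k[[x]]$ have finite Milnor number. Then
$$\lim_{N\to\infty}e_i(N)/N=\varepsilon_i\qquad(i=1,\ldots,\mu).$$
In particular,
$$b(f)=\lim_{N\to\infty}\frac{\length H/H_N}N,\qquad\Sw(f)=\lim_{N\to\infty}\frac{\length H_N/p^NH}N .$$
\end{theorem}
\begin{proof}
Theorem \ref{thm:radii}, specialized at $\lambda=1$, decomposes each $\phi\in\mathrm{Hom}_W(H,K)$ as $\sum_s\phi_s$, with $\phi_s$ in the fibre of $M_s^\vee$. Elements of $K\langle\lambda^{\pm1}\rangle$ have bounded Taylor coefficients at $z=0$. A change of basis over this ring therefore changes $\|u\|_j$ by a factor bounded independently of $u$ and $j$. Lemma \ref{lm:growth}, applied to each $M_s^\vee$ with $R=|\gamma|^s$, gives uniformly in $\phi$
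\begin{equation}\label{eq:growth}
\|u_\phi\|_j=e^{o(j)}\max_s\,p^{sj/(p-1)}|\phi_s|_0 .
\end{equation}
By Proposition \ref{pro:sol},
$$|\phi|_N=e^{o(N)}\max_s\,p^{-(1-s)N}|\phi_s|_0 .$$
On the other hand, in a basis of $H$ adapted to $H_N$ we have $|\phi|_0=\max|\phi_i|$ and $|\phi|_N=\max p^{-e_i(N)}|\phi_i|$. Hence $p^{-e_i(N)}$ is the minimum, over all subspaces of codimension $i-1$, of the supremum of $|\phi|_N/|\phi|_0$ on the subspace. Comparing the two descriptions gives $e_i(N)=\varepsilon_iN+o(N)$. The last two formulas follow by summing over $i$.
\end{proof}

\begin{theorem}\label{thm:test}
Let $N\geq1$.
\begin{itemize}
\item[(i)] If $\Sw(f)=0$, then $N-e_1(N)\leq\mu(\log_pN+2)$.
\item[(ii)] If $\Sw(f)>0$, then $N-e_1(N)>N/(2\mu^2)-5$.
\end{itemize}
Consequently $f$ has no wild vanishing cycles if and only if, for $N=30\mu^4$,
$$\langle p,F^{p-1}\rangle^N\Omega^n\subset p^{N-7\mu^2}\Omega^n+(d+dF\wedge)\Omega^{n-1}.$$
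\end{theorem}
\begin{proof}
Let $U$ be the matrix solution of $\partial U=0$ with $U(0)=1$. Put $j=(p-1)N$ and $X=\|U\|_j\geq1$. Proposition \ref{pro:sol} gives
\begin{equation}\label{eq:X}
X/p\leq p^{N-e_1(N)}\leq p^2NX .
\end{equation}

(i) All radii of $\cH$ equal $1$ by Theorem \ref{thm:radii}. We have $U=\sum G_i(1)z^i/i!$, where the matrix $G_i$ of $\nabla^i$ on $\cH$ is integral. Remark \ref{rm:facts}(f) gives $X\leq(pN)^{\mu-1}p^{\mu-1}$, and (i) follows from \eqref{eq:X}.

(ii) Let $\sigma>0$ be a break. Since $\sigma\dim\Phi_\sigma\geq1$ and $(1+\sigma)\dim\Phi_\sigma\leq\mu$, we have $s=\sigma/(1+\sigma)\geq1/\mu$. Put $\rho=|\gamma|^{1/(2\mu)}$. By Theorem \ref{thm:radii} and Lemma \ref{lm:growth}(i), $\cH^\vee$ has at $|z|=\rho$ the radius $|\gamma|^s/\rho\leq\rho$.

Let $U_j$ be the truncation of $U$ in degrees $\leq j$. The constant term of $\det U_j$ is $1$, so $|U_j^{-1}|_\rho\leq X^{\mu-1}$. Moreover $\partial U_j$ is divisible by $z^j$, with coefficients at most $X$. In the basis over $K_\rho$ formed by the columns of $U_j$, the connection is thus $d/dz+C$ with
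$$|C|_\rho\leq X^\mu\rho^j=X^\mu p^{-N/(2\mu)}.$$
Let $q$ be the power of $p$ with $2\mu<q\leq2p\mu$, so that $|q!|=|\gamma|^{q-1}$. Suppose that $|C|_\rho\leq|q!|$. The operators $d/dz$ and $(d/dz)^q$ have norms $\rho^{-1}$ and $|q!|\rho^{-q}$, so $(d/dz+C)^q$ has norm at most $|q!|\rho^{-q}$. All radii at $|z|=\rho$ would then be at least $|\gamma|\,|q!|^{-1/q}=|\gamma|^{1/q}>\rho$, a contradiction. Hence
$$X^\mu p^{-N/(2\mu)}>|q!|\geq p^{-4\mu},$$
and (ii) follows from \eqref{eq:X}.

Finally let $N=30\mu^4$. Since $\log_2\mu\leq\mu-1$, the bound in (i) is at most $\mu(4\mu+3)\leq7\mu^2$. The bound in (ii) is $15\mu^2-5\geq10\mu^2$.
\end{proof}

The next theorem compares two estimates for a single cokernel. Its length is governed by $b(f)$, while its number of generators is bounded below in terms of $\tau(f)$.

\begin{theorem}\label{thm:tau}
One has $\displaystyle\tau(f)\leq\frac p{p-1}\,b(f)$.
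\end{theorem}
\begin{proof}
Let $L=W[[z]]^\mu$ with the operator $\partial=d/dz-\cA$. For $j$ divisible by $p$ let $C_j$ be the cokernel of
$$\partial:L/z^{j+1}L\longrightarrow L/z^jL .$$
{\bf Step 1:} {\it The length of $C_j$.} The restriction of $\partial$ to $zL/z^{j+1}L$ has a block triangular matrix with scalar diagonal blocks $1,2,\ldots,j$. So it is injective, with cokernel of length $\mu\,v(j!)$. The induced map from $L/zL=H^\vee$ to this cokernel has kernel
$$\Lambda_j=\{\phi\in H^\vee:\|u_\phi\|_j\leq1\}.$$
By \eqref{eq:growth} and the argument in the proof of Theorem \ref{thm:main}, the length of $H^\vee/\Lambda_j$ is $\frac j{p-1}\sum_i(1-\varepsilon_i)+o(j)$. Therefore
$$\length C_j=\mu\,v(j!)-\length H^\vee/\Lambda_j=\frac{j\,b(f)}{p-1}+o(j).$$
{\bf Step 2:} {\it Reduction modulo $p$.} As $p$ divides $j$, the operator $\partial$ induces an endomorphism of $L/\langle p,z^j\rangle L$, whose cokernel is $C_j/pC_j$. The cokernel of $\partial^p$ has dimension at most $p\dim C_j/pC_j$. Now $\partial^p$ is $k[[z]]$-linear and equals minus the transpose of $\nabla^p$. By \eqref{eq:pcurv} its cokernel has dimension $j\dim Q/h^pQ=j\,\tau(f)$. Thus
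$$j\,\tau(f)\leq p\,\length C_j=\frac{p\,j\,b(f)}{p-1}+o(j),$$
and we let $j$ tend to infinity.
\end{proof}

The Milnor number may be infinite even when $\tau(f)$ is finite. In that case a general unit $u$ satisfies $\mu(uf)<\infty$, and $uf$ is integral over $J(uf)$ \cite[\S3]{HRS15}. So Theorem \ref{thm:tau} applies to every isolated hypersurface singularity, after a suitable choice of its equation.

\begin{corollary}\label{cor:curves}
Every reduced $f\in k[[x,y]]$ with $f(0)=0$ satisfies
$$\tau(f)\leq\frac p{p-1}\big(2\delta(f)-r(f)+1\big).$$
If $C\subset\mathbb P^2$ is an irreducible curve of degree $m$ and geometric genus $g$, then, summing over its singular points,
$$\frac{p-1}p\sum_P\tau_P+\sum_P(r_P-1)\leq(m-1)(m-2)-2g.$$
\end{corollary}
\begin{proof}
The numbers $\tau$, $\delta$ and $r$ do not change when $f$ is multiplied by a unit, so the first inequality follows from Theorem \ref{thm:tau}. The second follows from the first and the genus formula.
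\end{proof}

\begin{remark}\label{rm:sharp}{\rm
The constant is optimal for every $p$. For $x^p+x^{p+1}$ one has $\tau=p$ and $b=p-1$. For the curve $x^p+y^{p+1}=0$ one has $\tau=p^2$ and $2\delta-r+1=p(p-1)$. The surface $z^2+x^3+y^5=0$, of type $E_8$, has $b=8$, and $\tau=16,12,10$ for $p=2,3,5$; these are again cases of equality. For a related link between Jacobian numbers and genus change of regular curves over imperfect fields, see \cite{NT21}.
}\end{remark}

\begin{corollary}\label{cor:breaks}
Assume that $f^m\in J(f)$. Then every break of $\Phi(f)$ satisfies $\sigma\leq\frac{pm}{p-1}-1$, and $\mu(f)\leq\frac{pm}{p-1}\,b(f)$. For a general equation $uf$ of an isolated hypersurface singularity, these bounds hold with $m=n$.
\end{corollary}
\begin{proof}
Theorem \ref{thm:radii} and \eqref{eq:nilp} give $\varepsilon_i\geq\frac{p-1}{pm}$ for all $i$. This is the first bound, and summing over $i$ gives the second. For general $u$ the series $uf$ is integral over $J(uf)$, so $(uf)^n\in J(uf)$ by the Brian\c con--Skoda theorem \cite{LS81}.
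\end{proof}

The first two bounds are attained by $f=x^p+x^{pm+1}$, for which $f^m\in J(f)$, $\mu(f)=pm$ and $b(f)=p-1$.

\end{document}
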